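\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Large deviations for random coverings]{Large deviations and concentration for random coverings of closed surfaces and 2-orbifolds}
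\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a uniformly random degree-$n$ covering of a closed surface of genus at least two on the scale of the whole covering. We prove a large deviation principle for its colourings: the expected number with local statistics close to $\mu$ grows exponentially in $n$ at a rate $f(\mu)$, which is an explicit Euler characteristic of entropies. This extends Bowen's $f$-invariant from free groups to surface groups. We also prove concentration of measure on the space of coverings, by comparison with an explicit configuration model. Together these results make the first and second moment methods of random graph theory available for closed surfaces. Cone points and non-orientable surfaces are allowed.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Sigma$ be a closed connected 2-orbifold without mirrors, and $\Gamma$ its orbifold fundamental group. The degree-$n$ coverings of $\Sigma$ with a labelled fibre form the finite set
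\[
\X_n=\Hom(\Gamma,S_n),
\]
which we equip with the uniform measure $\PP_n$. Bounded regions of a random covering are well understood, by work of Magee and Puder \cite{MP} for orientable surfaces and of Klukowski \cite{Klu} for orbifolds. Many basic quantities cannot be read off from bounded regions. Examples are the cost of cutting the covering in half, the size of its largest independent set, and the free energy of a spin system on it.

For random regular graphs such quantities are studied with three tools: first moments of the number of colourings, second moments, and concentration of measure. All three rest on the independence of the generating permutations. For a closed surface the generators are conditioned on a relation of probability about $1/n!$, and the usual arguments do not apply. This article supplies the three tools.

We assume throughout that \emph{the surface underlying $\Sigma$ has Euler characteristic at most $-2$}. This covers every orientable surface of genus at least 2 and every non-orientable one of genus at least 4, with arbitrary cone points. Cutting along a handle gives a presentation
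\begin{equation}\label{eq:pres}
\Gamma=\langle F,b\mid bab^{-1}=a'\rangle,\qquad F=\langle a\rangle*G,\qquad a'=Wa,
\end{equation}
where $G$ is a free product of cyclic groups and $W\in G$. Let $S$ be the set of generators of the cyclic free factors of $F$.

Fix a finite set $A$ of colours, and let $\Gamma$ act on $A^\Gamma$ by $(g\omega)(h)=\omega(hg)$. The local statistics of a colouring $x\colon[n]\to A$ of $\phi\in\X_n$ are recorded by its \emph{empirical measure}
\[
P_{\phi,x}=\frac1n\sum_{i=1}^n\delta_{\omega_i},\qquad \omega_i(h)=x(\phi(h)i).
\]
It belongs to the weak-$*$ compact space of invariant probability measures on $A^\Gamma$. For a subset $\cO$ of this space, let $N_\phi(\cO)$ be the number of $x$ with $P_{\phi,x}\in\cO$.

For an invariant measure $\mu$ and a finite set $K\subseteq\Gamma$, let $H_\mu(K)$ be the Shannon entropy of the marginal of $\mu$ on $K$. Put
\[
e_s(K)=\begin{cases}H_\mu(K\cup Ks)-H_\mu(K)&\text{if $s$ has infinite order,}\\ \frac1qH_\mu(K\langle s\rangle)&\text{if $s$ has order $q$,}\end{cases}
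\]
and
\begin{equation}\label{eq:bethe}
B_\mu(K)=H_\mu(K)+\sum_{s\in S}\bigl(e_s(K)-H_\mu(K)\bigr).
\end{equation}
The process seen through the window $K$ has an $f$-invariant along $F$, in the sense of Bowen, and an entropy rate along $\langle a\rangle$. They are
\[
f^F_\mu(K)=\inf_{1\in K'\subseteq F}B_\mu(KK'),\qquad h_\mu(K)=\lim_{\ell\to\infty}\frac1\ell H_\mu\bigl(K\{1,a,\dots,a^{\ell-1}\}\bigr).
\]
Here and below, infima are over finite sets. Our invariant is the vertex term minus the edge term of the splitting \eqref{eq:pres}:
\begin{equation}\label{eq:f}
f(\mu)=\inf_{1\in K\subseteq\Gamma}\Bigl(f^F_\mu(K\cup Kb^{-1})-h_\mu(K)\Bigr)\in[-\infty,\infty).
\end{equation}

\begin{theorem}\label{thm:ldp}
The function $f$ is upper semicontinuous, and the infimum in \eqref{eq:f} is the limit along balls in $\Gamma$. For every open set $\cO$ and every closed set $\mathcal C$ of invariant measures,
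\[
\liminf_{n\to\infty}\frac1n\log\E_n[N_\phi(\cO)]\geqslant\sup_\cO f,\qquad
\limsup_{n\to\infty}\frac1n\log\E_n[N_\phi(\mathcal C)]\leqslant\sup_{\mathcal C}f.
\]
\end{theorem}

In particular $f$ does not depend on the chosen splitting. It also has the formal properties of its free group counterpart.

\begin{corollary}\label{cor:inv}
The following hold.
\begin{enumerate}
\item If $(A^\Gamma,\mu)$ and $(A'^{\,\Gamma},\mu')$ are measurably isomorphic $\Gamma$-systems, then $f(\mu)=f(\mu')$.
\item For any two invariant measures, $f(\mu\times\mu')=f(\mu)+f(\mu')$.
\item For every continuous $U\colon A^\Gamma\to\mathbb R$ the annealed free energy exists, and
\[
\lim_{n\to\infty}\frac1n\log\E_n\Bigl[\sum_xe^{n\int U\,dP_{\phi,x}}\Bigr]=\max_\mu\Bigl(f(\mu)+\int U\,d\mu\Bigr).
\]
\end{enumerate}
\end{corollary}

\begin{example}\label{ex:finite}
Let $\Gamma$ act on a set $A$ of size $k$, and let $\mu$ be the law of $(h\alpha)_{h\in\Gamma}$ for a uniform $\alpha\in A$. Then $H_\mu(K)=\log k$ for every nonempty $K$, so
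\[
f(\mu)=\chi^{\mathrm{orb}}(\Sigma)\log k.
\]
Treating all the generators of $\Gamma$ as independent would give the smaller value $(\chi^{\mathrm{orb}}(\Sigma)-1)\log k$. Thus the relation matters at the exponential scale.
\end{example}

Our second theorem concerns the metric $d$ on $\X_n$, where $d(\phi,\phi')$ is the proportion of points of $[n]$ at which some generator in $S\cup\{b\}$ acts differently under $\phi$ and $\phi'$.

\begin{theorem}\label{thm:conc}
There is $c=c(\Gamma)>0$ such that, for every $\delta\in(0,\frac12]$ and all sufficiently large $n$, any two subsets of $\X_n$ of measure at least
\[
\exp\Bigl(-\frac{c\,\delta^4}{\log^2(1/\delta)}\,n\Bigr)
\]
are within distance $\delta$ of each other.
\end{theorem}

Hence every Lipschitz function on $\X_n$ is exponentially concentrated around its median. This applies to the bisection width and the independence number of the Schreier graph, and to the log-partition function of any finite-range spin system, each divided by $n$. The order $n$ of the exponent is optimal. Indeed, by Example~\ref{ex:finite} with $k=2$ and the trivial action, coverings with an almost invariant half have probability at least $e^{-O(n)}$ and lie far from typical ones.

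We deduce Theorem~\ref{thm:conc} from Theorem~\ref{thm:model}, which couples a uniform covering, up to small distance, with a configuration model built from independent random choices. Combining Theorems~\ref{thm:ldp} and~\ref{thm:conc} gives statements about a typical covering.

\begin{corollary}\label{cor:moments}
Let $\mu$ be an invariant measure on $A^\Gamma$.
\begin{enumerate}
\item If $f(\mu)<0$, then $\PP_n(N_\phi(\cO)>0)$ is exponentially small for some neighbourhood $\cO$ of $\mu$.
\item Suppose $f(\mu)>-\infty$, and $f(\lambda)\leqslant2f(\mu)$ for every invariant coupling $\lambda$ of $\mu$ with itself. Then for every $\eta>0$ and every sufficiently small neighbourhood $\cO$ of $\mu$,
\[
\PP_n\Bigl(\Bigl|\frac1n\log N_\phi(\cO)-f(\mu)\Bigr|\leqslant\eta\Bigr)\to1.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
The assumption on the Euler characteristic enters through the presentation \eqref{eq:pres} and Lemma~\ref{lmm:fibres}. We do not treat the remaining orbifolds, such as those of triangle groups. We also do not claim that the medians of general Lipschitz functions converge as $n\to\infty$.
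\end{remark}

\subsection{Motivation and related work}

\subsubsection{Random coverings}
The articles \cite{MP,Klu} compute the expected number of copies of a fixed complex in a random covering, which is of order $n^{\chi}$ for a suitable Euler characteristic $\chi$; see also \cite{PZ,Cas}. Effective versions of such expansions lead to spectral gaps \cite{MNP} and to strong convergence \cite{MPvH}. These works use character sums for $S_n$, and their expansions concern patterns much smaller than $n$. A colouring is a pattern of size $n$. Formula \eqref{eq:f} shows that an Euler characteristic still governs the count, with cells now weighted by entropy.

\subsubsection{The $f$-invariant and sofic entropy}
Bowen introduced the $f$-invariant for free groups in \cite{Bow1}. In \cite{Bow2} he identified it with the growth rate of the expected number of colourings of a random action, which is the free group case of Theorem~\ref{thm:ldp}. See \cite{Sew,ABL} for groups with torsion, \cite{BC} for related large deviation principles on random graphs, and \cite{Bow3} for a survey. To our knowledge, no such formula was previously known for a surface group of genus at least two. The additivity in Corollary~\ref{cor:inv} fails for general sofic entropies \cite{Aus}.

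\subsubsection{Concentration and the second moment method}
For free groups, concentration follows from Maurey's inequality on $S_n$ \cite{Mau}. The use of concentration to boost a second moment bound is standard in random graph theory. Statements close to Corollary~\ref{cor:moments} for trees and free groups appear in \cite{BBS,Shr}. We know of no earlier concentration inequality on $\X_n$ for a closed surface.

\subsubsection{Cutting along cyclic subgroups}
Cutting the orbits of an amenable subgroup into finite pieces and rematching them is a familiar idea. It is used for cost \cite{Gab}, for soficity of amalgams \cite{ES}, and for sofic dimension \cite{DKP}. These arguments, like the repair of approximate surface group actions in \cite{LLM}, tolerate changes at a small proportion of the points. A change at $\eps n$ points can alter a count by $n^{\eps n}$, which would swamp the quantities in our theorems. The main work of this article is to cut and reglue while losing only a small exponential factor.

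\subsection{Overview and organisation}

An action of $F$ determines $b$ up to the centraliser of $a$, but in a very unstable way. We remove this rigidity by choosing a sparse, nearly $b$-invariant set $M$ of size $m$ and forgetting the values of $a$ on it. Geometrically, we cut the covering along a sparse family of lifts of a simple curve crossing $a$. The cycles of $a$ and of $a'$ then fall into $m$ segments each, and $b$ becomes a matching between the two families. Forgetting loses a factor $m!$, and the matching restores it. If the matching must respect colours, it restores only about $m!\,e^{-hn}$, where $h$ is the entropy rate along $a$. This is the second term of \eqref{eq:f}.

Section~\ref{sec:setup} sets up the combinatorics. Section~\ref{sec:master} states the master count, Theorem~\ref{thm:master}, and deduces Theorem~\ref{thm:ldp} and the corollaries. Section~\ref{sec:free} gives the background on free products. Section~\ref{sec:upper} cuts coverings open and proves the upper bound in the master count. Section~\ref{sec:lower} closes them up and proves the lower bound. Section~\ref{sec:conc} constructs the configuration model and proves Theorem~\ref{thm:conc}. Two elementary lemmas are proved in Section~\ref{sec:aux}.

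\subsection{Notation}
Permutations compose from right to left. We write $a,b,a'$ also for the images of these elements under the action at hand.

\smallskip\noindent
\begin{tabular}{rl}
$\psi$, $w$&restriction of the action to $G$, and the permutation $\psi(W)$\\
$g_n$&the number $\#\Hom(G,S_n)$\\
$\cyc(\sigma)$&number of cycles of $\sigma$\\
$\Ent(\eps)$&the binary entropy $-\eps\log\eps-(1-\eps)\log(1-\eps)$\\
$\nu_\ell$, $h(\nu)$&law of $\ell$ consecutive letters, and entropy rate, of a process $\nu$\\
$|t|$&length of a word $t$ in the colours
\end{tabular}

\section{Setup: actions, segments and colourings}\label{sec:setup}

The group $G$ is freely generated by cyclic groups, one for each remaining standard generator of $\Gamma$. Two of these generators, $c_1$ and $c_2$, have infinite order and satisfy
\[
W=[c_1,c_2]\,W'\qquad\text{or}\qquad W=c_1^2c_2^2\,W'.
\]
Here $W'$ is a product of commutators or squares of other generators and of the generators at the cone points, each of the latter appearing once. Call a sign \emph{admissible} if it is $+1$, or if $\Sigma$ has a cone point of even order. The sign of $\psi(W)$ is always admissible.

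The number of solutions of $\sigma^q=1$ in $S_n$ satisfies
\begin{equation}\label{eq:tau}
\tau_q(n)=(n!)^{1-1/q}e^{o(n)};
\end{equation}
see \cite{Mue}, or multiply the ratios in \cite[Lemma 8.1]{Klu}. Hence $g_n=(n!)^\kappa e^{o(n)}$ for a constant $\kappa$. The next two lemmas are proved in Section~\ref{sec:aux}.

\begin{lemma}\label{lmm:fibres}
For $n\geqslant2$, uniformly over $\sigma\in S_n$ of admissible sign,
\[
\#\{\psi\in\Hom(G,S_n)\mid\psi(W)=\sigma\}=e^{o(n)}g_n/n!.
\]
Consequently $\#\X_n=e^{o(n)}n!\,g_n$, and the law of $(a,b)$ under $\PP_n$ is at most $e^{o(n)}$ times the uniform measure on $S_n^2$.
\end{lemma}

\begin{lemma}\label{lmm:cycles}
A uniform $\sigma\in S_n$ has at least $k$ cycles with probability at most $\exp\bigl(-(1-o(1))k\log n+o(n)\bigr)$, uniformly in $k$.
\end{lemma}

\begin{definition}
Let $\sigma$ be a permutation and $M$ a set of points. Deleting the edges $i\to\sigma i$ with $i\in M$ leaves $|M|$ directed paths, the \emph{$M$-segments} of $\sigma$, together with the \emph{unmarked cycles}, which miss $M$. The \emph{length} of a segment is its number of points. Given a colouring, its \emph{word} is the sequence of their colours.
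\end{definition}

The $M$-segments of both $a$ and $a'=wa$ are determined by $\psi$, $M$, and the values of $a$ off $M$.

Empirical measures of coloured $F$-actions are defined as for $\Gamma$. We often use that they are robust: changing a coloured action at $\eps n$ points, or adding $\eps n$ points, changes any fixed marginal of the empirical measure by $O(\eps)$.

The following lemma lets us pass from windows back to single colours.

\begin{lemma}\label{lmm:recode}
Let a group with a finite generating set act on $[n]$, and let $K$ be a ball in its word metric. Call $z\colon[n]\to A^K$ \emph{$\delta$-coherent} if all but $\delta n$ points $i$ satisfy
\[
z(si)(k)=z(i)(ks)\quad\text{for every generator $s$ and all $k$ with }k,ks\in K.
\]
For such $z$, the colouring $x(i)=z(i)(1)$ satisfies $z(i)=(x(ki))_{k\in K}$ for all but $O_K(\delta n)$ points. Each $x$ arises from at most $e^{\eta(\delta)n}$ such $z$, where $\eta(\delta)\to0$ as $\delta\to0$.
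\end{lemma}

\begin{proof}
Write $k=k's^{\pm1}$ with $k'$ shorter than $k$. Then $z(i)(k)=z(s^{\pm1}i)(k')$ for all but $\delta n$ points, and the first claim follows by induction on the length of $k$. Given $x$, the map $z$ is specified by the exceptional points and its values there.
\end{proof}

\section{Master counting theorem}\label{sec:master}

Let $C$ be a finite set. We consider colourings $y=(y^+,y^-)\colon[n]\to C\times C$, and call $i$ a \emph{mismatch} if $y^-(bi)\neq y^+(i)$. For a set $\cU$ of $F$-invariant measures on $(C\times C)^F$, put
\[
Z_n(\cU,\delta)=\E_n\bigl[\#\{y\mid P_{\phi|_F,y}\in\cU,\ y\text{ has at most }\delta n\text{ mismatches}\}\bigr].
\]
For an $F$-invariant measure $\lambda$, define $B_\lambda$ by \eqref{eq:bethe} and put $f^F(\lambda)=\inf_{1\in K\subseteq F}B_\lambda(K)$.

\begin{theorem}\label{thm:master}
Let $\lambda$ be an $F$-invariant law of a pair $(\omega^+,\omega^-)\in(C\times C)^F$. Suppose that $(\omega^+(a^j))_{j\in\mathbb Z}$ and $(\omega^-(a'^{\,j}))_{j\in\mathbb Z}$ have the same law $\nu$. Then the following hold, with $\cU$ ranging over neighbourhoods of $\lambda$.
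\begin{enumerate}
\item $\inf_\cU\limsup_n\frac1n\log Z_n(\cU,0)\leqslant f^F(\lambda)-h(\nu)$.
\item $\liminf_n\frac1n\log Z_n(\cU,\delta)\geqslant f^F(\lambda)-h(\nu)$ for every $\cU$ and every $\delta>0$.
\end{enumerate}
\end{theorem}

The two parts are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}.

\subsection{Proof of Theorem~\ref{thm:ldp}}

Let $\Phi(K)$ be the expression under the infimum in \eqref{eq:f}. Write
\[
s^+(\mu)=\inf_\cO\limsup_n\tfrac1n\log\E_n[N_\phi(\cO)],\qquad s^-(\mu)=\inf_\cO\liminf_n\tfrac1n\log\E_n[N_\phi(\cO)],
\]
where $\cO$ ranges over neighbourhoods of $\mu$.

Given $K\ni1$, take $C=A^K$. For $\omega$ with law $\mu$, let $\lambda$ be the law of
\[
\omega^+(h)=(\omega(kh))_{k\in K},\qquad\omega^-(h)=(\omega(kb^{-1}h))_{k\in K}\qquad(h\in F).
\]
Since $b^{-1}a'^{\,j}=a^jb^{-1}$ and $\mu$ is invariant, Theorem~\ref{thm:master} applies, and $f^F(\lambda)-h(\nu)=\Phi(K)$.

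To a colouring $x$ associate $y^+(i)=(x(ki))_{k\in K}$ and $y^-(i)=y^+(b^{-1}i)$. This map is injective, and $y$ has no mismatches. If $P_{\phi,x}$ is close to $\mu$, then $P_{\phi|_F,y}$ is close to $\lambda$. Part (1) of Theorem~\ref{thm:master} gives $s^+(\mu)\leqslant\Phi(K)$.

Conversely, fix a neighbourhood $\cO$ of $\mu$. Let $K$ be a ball so large that $\cO$ contains every invariant measure whose marginal on $K$ is close enough to that of $\mu$. Suppose $y$ is counted by $Z_n(\cU,\delta)$, with $\cU$ and $\delta$ small. We claim that $y^+$ is $2\delta$-coherent. For $s\in S$ the required identity holds $\lambda$-almost surely, so it holds at most points once $\cU$ is small. For $s=b$ and $k,kb\in K$, we have at most points
\[
y^+(i)(kb)=y^-(bi)(kb)=y^+(bi)(k).
\]
The first equality holds unless $i$ is a mismatch, and the second holds $\lambda$-almost surely.

By Lemma~\ref{lmm:recode}, the colouring $x=y^+(\cdot)(1)$ has $P_{\phi,x}\in\cO$. It determines $y^+$, and hence $y^-$, outside $O_K(\delta n)$ points. Applying part (2) of Theorem~\ref{thm:master} and letting $\delta\to0$ gives $\liminf_n\frac1n\log\E_n[N_\phi(\cO)]\geqslant\Phi(K)$.

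Writing $K_r$ for the ball of radius $r$, we have shown that
\[
s^+(\mu)\leqslant f(\mu)\leqslant\liminf_r\Phi(K_r)\leqslant\limsup_r\Phi(K_r)\leqslant s^-(\mu)\leqslant s^+(\mu).
\]
So all these numbers agree. The function $s^+$ is upper semicontinuous by its definition. The bound for open sets follows from $s^-=f$. The bound for closed sets follows from $s^+=f$ by passing to a finite subcover.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:inv}]
For (1) we follow \cite{Bow2}. Fix a neighbourhood $\cO'$ of $\mu'$ and $\eta>0$. Approximate the inverse isomorphism by a rule $\alpha'$ that depends on finitely many coordinates, and then the isomorphism by such a rule $\alpha$. We can arrange that $\alpha_*\mu\in\cO'$, and that $\alpha'\circ\alpha$ returns the original colour with $\mu$-probability greater than $1-\eta$. If $P_{\phi,x}$ is close enough to $\mu$, then applying $\alpha$ to $x$ gives a colouring counted by $N_\phi(\cO')$ that determines $x$ outside $2\eta n$ points. Letting $\eta\to0$ and shrinking $\cO'$ gives $f(\mu)\leqslant f(\mu')$. The reverse inequality is symmetric.

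For (2), Shannon entropies add over products. Both infima in the definition of $f$ are limits along balls, by Theorem~\ref{thm:ldp} and Proposition~\ref{prop:free}, so they add too. Part (3) is Varadhan's lemma applied to Theorem~\ref{thm:ldp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moments}, assuming Theorem~\ref{thm:conc}]
Part (1) and the upper bound in part (2) follow from Markov's inequality.

For the lower bound, choose $\delta>0$ and a neighbourhood $\cO_1$ of $\mu$ such that $N_{\phi'}(\cO)\geqslant N_\phi(\cO_1)$ whenever $d(\phi,\phi')\leqslant\delta$. Let $e^{-c'n}$ be the threshold in Theorem~\ref{thm:conc} for this $\delta$. The square of $N_\phi(\cO_1)$ counts colourings by $A\times A$ whose two marginals lie in $\cO_1$. By Theorem~\ref{thm:ldp}, upper semicontinuity and the hypothesis, after shrinking $\cO_1$ we have
\[
\E_n[N_\phi(\cO_1)^2]\leqslant e^{(2f(\mu)+c'/2)n},\qquad\E_n[N_\phi(\cO_1)]\geqslant e^{f(\mu)n-o(n)}
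\]
for large $n$. By the Paley--Zygmund inequality, the set where $N_\phi(\cO_1)$ is at least half its mean has measure at least $e^{-c'n}$. By Theorem~\ref{thm:conc}, the coverings at distance greater than $\delta$ from this set have measure less than $e^{-c'n}$.
\end{proof}

\section{Background: free products of cyclic groups}\label{sec:free}

For free groups the next statement is due to Bowen \cite{Bow2}. We include the proof, by the same method, since we need torsion and a limit along all $n$.

\begin{proposition}\label{prop:free}
Let $\lambda$ be an invariant measure on $A^F$. For a neighbourhood $\cV$ of $\lambda$, let $Y_n(\cV)$ be the expected number of colourings with empirical measure in $\cV$, for a uniform element of $\Hom(F,S_n)$. Then
\[
\inf_\cV\limsup_n\tfrac1n\log Y_n(\cV)=\inf_\cV\liminf_n\tfrac1n\log Y_n(\cV)=f^F(\lambda),
\]
and $B_\lambda(K)\to f^F(\lambda)$ along balls $K$.
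\end{proposition}

\begin{proof}
The \emph{one-step statistics} of a colouring $z$ are the empirical distributions of $(z(i),z(si))$ for $s\in S$ of infinite order, and of $(z(s^ji))_{0\leqslant j<q}$ for $s\in S$ of order $q$. They take polynomially many values. We first count colourings whose one-step statistics are close to those of $\lambda$.

Fix $z$ with $n_\alpha$ points of colour $\alpha$, and put $p=(n_\alpha/n)$. There are $e^{nH(p)+o(n)}$ colourings with these frequencies. The generators in $S$ are independent, so we treat them separately.

If $s$ has infinite order, prescribed pair counts $n_{\alpha\beta}$ with margins $(n_\alpha)$ occur with probability
\[
\frac{(\prod_\alpha n_\alpha!)^2}{n!\prod_{\alpha,\beta}n_{\alpha\beta}!}=\exp\bigl(nH((n_{\alpha\beta}/n))-2nH(p)+o(n)\bigr).
\]

Suppose $s$ has order $q$. Prescribe the number $n_t$ of coloured cycles of each isomorphism type $t$, and let $v_t$ be the number of automorphisms of $t$. There are $\prod_\alpha n_\alpha!/\prod_t(n_t!\,v_t^{n_t})$ permutations with these counts. Put $k=\sum_tn_t$. By \eqref{eq:tau} and Stirling's formula, their total probability is
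\begin{equation}\label{eq:torsion}
\exp\Bigl(-nH(p)-\sum_tn_t\log\frac{v_tn_t}{n}-\Bigl(k-\frac nq\Bigr)(\log n-1)+o(n)\Bigr).
\end{equation}
If $j$ points lie on cycles shorter than $q$, then $k-n/q\geqslant j/q$. So the terms with $j\geqslant n/\sqrt{\log n}$ are smaller than every exponential. When $j=o(n)$, a type $t$ of length $q$ accounts for $q/v_t$ words, each of frequency $v_tn_t/n+o(1)$. The second term of \eqref{eq:torsion} is then $n/q$ times the entropy of the one-step statistic, up to $o(n)$. The third term is non-positive, and is $o(n)$ if $j=O(1)$.

By rounding, the one-step statistics of $\lambda$ can be realised up to $O(1/n)$, with $j=O(1)$. Multiplying the above factors, the expected number of colourings with one-step statistics near those of $\lambda$ is at least $e^{nB_\lambda(\{1\})-o(n)}$. It is at most $e^{n(B_\lambda(\{1\})+\eta)}$ for large $n$, where $\eta\to0$ as the tolerance shrinks.

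Apply this to the process with colours $A^K$ obtained by viewing $\lambda$ through a window $K\ni1$. A colouring by $A$ determines one by $A^K$ injectively, so the upper growth rate is at most $B_\lambda(K)$. If $K$ is a ball, colourings by $A^K$ with nearly the right one-step statistics are nearly coherent. Lemma~\ref{lmm:recode} then gives $\liminf_n\frac1n\log Y_n(\cV)\geqslant B_\lambda(K)$ for each $\cV$ and all large balls $K$. We conclude as in the proof of Theorem~\ref{thm:ldp}.
\end{proof}

\section{Cutting coverings open}\label{sec:upper}

\subsection{Marking and decoding}

An \emph{arc} is a set of the form $\{i,bi,\dots,b^ji\}$, with \emph{initial point} $i$. It may be a whole cycle of $b$. We will cut along a union of arcs. Each arc costs a factor $n^{O(1)}$ in the counting, so their number must be small compared with $n/\log n$.

\begin{lemma}\label{lmm:mark}
Fix $\eps\in(0,\frac12)$, $R>0$, $L\in\mathbb N$ and a finite set $C$. For large $n$ there is $\X_n'\subseteq\X_n$ with $\PP_n(\X_n\setminus\X_n')\leqslant e^{-Rn/2}$ such that every $\phi\in\X_n'$ has $\cyc(a)\leqslant Rn/\log n$. Moreover, for every $\phi\in\X_n'$ and $z\colon[n]\to C$ there is a set $M$ with the following properties.
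\begin{enumerate}
\item $M$ is a union of at most $J=3\eps Rn/\log n$ arcs.
\item $|M|=\eps n+o(n)$. For every word $t$ with $|t|\leqslant L$, the number of $M$-segments of $a$ with word $t$ is
\[
m_t=\eps^2(1-\eps)^{|t|-1}\cdot\#\{i\mid(z(i),z(ai),\dots,z(a^{|t|-1}i))=t\}+o(n).
\]
\end{enumerate}
The error terms are uniform in $\phi$ and $z$.
\end{lemma}

\begin{proof}
Put $T=\lceil\log^2n\rceil$. By a fixed rule, divide each cycle of $b$ into arcs of $T$ points and at most one shorter arc. Let $\X_n'$ consist of the $\phi$ such that
\begin{itemize}
\item both $a$ and $b$ have at most $Rn/\log n$ cycles, and
\item for each $1\leqslant j\leqslant L$, fewer than $n/\sqrt{\log n}$ points $i$ lie on the same arc as $a^ji$.
\end{itemize}
By Lemma~\ref{lmm:fibres}, at the cost of a factor $e^{o(n)}$ we may estimate its complement with $a$ and $b$ independent and uniform. The first condition fails with probability at most $e^{-Rn+o(n)}$, by Lemma~\ref{lmm:cycles}.

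Suppose the first condition holds and the second fails for some $j$. Discard the $O(n/\log n)$ points on cycles of $a$ of length at most $L$. Among the remaining offending points, greedily select $k=\lfloor n/(4L\sqrt{\log n})\rfloor$ that are at least $L$ steps of $a$ apart. Let $D$ be the set of the corresponding points $a^{j-1}i$. Knowing $a$ off $D$, we can walk back from each point of $D$ to its $i$. Given $b$, this leaves at most $T$ choices for each value of $a$ on $D$. So the probability of this case is at most $L\,2^nT^k/k!$, which is smaller than every exponential.

Now fix $\phi\in\X_n'$, and put each arc into $M$ independently with probability $\eps$. There are at most $(R+o(1))n/\log n$ arcs, so (1) holds with probability at least $\frac12$ by Markov's inequality.

For all but $o(n)$ points $i$, the points $a^{-1}i,i,\dots,a^{L-1}i$ lie on distinct arcs. A segment of length $\ell\leqslant L$ starts at such an $i$ with probability $\eps^2(1-\eps)^{\ell-1}$. So the counts in (2) have the stated means. Each is a sum of at most $n$ indicators, each of which is independent of all but $O_L(T)$ others. The variances are $O_L(nT)$, and Chebyshev's inequality gives (2) with probability $1-o(1)$.
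\end{proof}

Suppose $M$ is a union of at most $J$ arcs. The \emph{end data} of $(\phi,M)$ consist of the set $bM$, the initial points of the arcs, and the values of $a$ at these initial points. Since $|M\triangle bM|\leqslant2J$, the end data take at most $(n+1)^{4J}$ values for a given $M$.

\begin{lemma}\label{lmm:decode}
The permutation $b$ maps the $M$-segments of $a$ bijectively onto the $bM$-segments of $a'$. The latter are determined by $M$, $\psi$, the values of $a$ off $M$, and the end data. The action $\phi$ is determined by these together with the bijection of segments and the image under $b$ of one point from each unmarked cycle of $a$.
\end{lemma}

\begin{proof}
The first claim follows from $ba=a'b$. Every point of $M\setminus bM$ is an initial point of an arc. So we know $a$, and hence $a'=wa$, off $bM$. This gives the second claim.

The bijection determines $b$ on all segments. An unmarked cycle of $a$ is sent to a cycle of $a'$ missing $bM$, so one value determines $b$ on it. Finally, the relation $a(bi)=w^{-1}b\,a(i)$ determines $a$ along each arc from its initial point.
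\end{proof}

\subsection{Proof of Theorem~\ref{thm:master}(1)}

Fix a real number $f_0>f^F(\lambda)$ and $\eta>0$. We choose parameters in the following order.

By Proposition~\ref{prop:free}, there is a neighbourhood $\cV$ of $\lambda$ such that, for large $n$, at most $n!\,g_ne^{f_0n}$ coloured $F$-actions $(a,\psi,y)$ have empirical measure in $\cV$. Choose $R>0$ with $2\log|C|-R/2<f_0-h(\nu)$. Choose $\eps>0$ and a neighbourhood $\cU$ such that $\Ent(\eps)+12\eps R<\eta$, and such that changing $a$ at $2\eps n$ points moves an empirical measure in $\cU$ only within $\cV$. We choose $L$, and shrink $\cU$, below.

Coverings outside $\X_n'$ contribute at most $|C|^{2n}e^{-Rn/2}\leqslant e^{(f_0-h(\nu))n}$ to $Z_n(\cU,0)$. For every other pair $(\phi,y)$ counted by $Z_n(\cU,0)$, choose $M$ by Lemma~\ref{lmm:mark} with $z=y^+$. Put $m=|M|$. Let $m_*$ be the number of $M$-segments of $a$ longer than $L$, and $u$ the number of unmarked cycles of $a$.

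We claim that, for large $L$ and small $\cU$,
\begin{equation}\label{eq:multinomial}
m_*!\prod_{|t|\leqslant L}m_t!\leqslant m!\,e^{-(h(\nu)-\eta)n}.
\end{equation}
Up to $o(n)$, the logarithm of $m!/(m_*!\prod m_t!)$ is $m$ times the entropy of the distribution $(m_t/m,m_*/m)$. This entropy is at least the conditional entropy given the length. If the word frequencies are those of $\nu$, Lemma~\ref{lmm:mark}(2) therefore bounds the logarithm below, up to $o(n)$, by
\[
n\sum_{\ell\leqslant L}\eps^2(1-\eps)^{\ell-1}H(\nu_\ell)\geqslant n\,h(\nu)\sum_{\ell\leqslant L}\ell\,\eps^2(1-\eps)^{\ell-1}.
\]
The last sum tends to 1 as $L\to\infty$. Fixing a large $L$ and shrinking $\cU$ gives \eqref{eq:multinomial} by continuity.

Call $(M,a|_{[n]\setminus M},\psi,y)$ the \emph{skeleton} of $(\phi,y)$. There are no mismatches, so $b$ sends a segment with $y^+$-word $t$ to a segment with $y^-$-word $t$. By Lemma~\ref{lmm:decode} and \eqref{eq:multinomial}, each skeleton arises from at most
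\begin{equation}\label{eq:perskeleton}
(n+1)^{4J}\cdot n^um!\cdot e^{-(h(\nu)-\eta)n}
\end{equation}
pairs. Note that $(n+1)^{4J}=e^{12\eps Rn+o(n)}$.

It remains to sum $n^um!$ over skeletons. Given a skeleton, let $M^+$ be $M$ together with the least point of each unmarked cycle. Forget $a$ on $M^+$, and extend it to a permutation $\tilde a$ in an arbitrary way. The number of extensions is
\[
(m+u)!\geqslant m!\,u!\geqslant m!\,n^ue^{-o(n)},
\]
because $u=o(n)$. Each triple $(\tilde a,\psi,y)$ has empirical measure in $\cV$. Together with $M$ and $M^+$ it determines the skeleton, since each forgotten edge of an unmarked cycle is the one that closes up its path. There are at most $e^{\Ent(\eps)n+o(n)}$ pairs $(M,M^+)$. Hence
\[
\sum_{\text{skeletons}}n^um!\leqslant e^{\Ent(\eps)n+o(n)}\,n!\,g_ne^{f_0n}.
\]
Combine this with \eqref{eq:perskeleton} and divide by $\#\X_n=e^{o(n)}n!\,g_n$. We get
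\[
\limsup_n\tfrac1n\log Z_n(\cU,0)\leqslant f_0-h(\nu)+2\eta.
\]
Letting $\eta\to0$ and $f_0\downarrow f^F(\lambda)$ completes the proof.\qed

\section{Closing coverings up}\label{sec:lower}

\subsection{Completion of a partial matching}

A matching of segments gives only an approximate action of $\Gamma$. We turn it into an exact one by adding two sets of points. The first absorbs the unmatched segments, and the second joins the two sides of the cut. What matters is the number of ways to do this. Each added set of $N$ points must contribute about $N!\,g_N$, as much as an unconstrained covering of that size.

\begin{lemma}\label{lmm:close}
Let $(a,\psi)$ be an action of $F$ on a finite set $X$, and let $M\subseteq X$ have $m$ points. Match some $M$-segments of $a$ with $M$-segments of $a'$ of the same lengths, leaving $m'\geqslant2$ segments and $N$ points unmatched on each side. Let $Y$ and $Z$ be new sets of sizes $N$ and $N_1=m+m'$. Then there are at least
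\[
m'!\cdot N!\,g_N\cdot N_1!\,g_{N_1}\cdot e^{-O(N+N_1)}
\]
actions of $\Gamma$ on $X\sqcup Y\sqcup Z$ with the following properties. The group $G$ acts on $X$ by $\psi$. The generator $a$ is unchanged on $X\setminus M$ and sends $M$ into $Z$. The generator $b$ sends each matched segment onto its partner, in order.
\end{lemma}

\begin{proof}
We must arrange that
\begin{equation}\label{eq:relation}
b\,a(i)=w\,a\,b(i)
\end{equation}
for every point $i$. Forget $a$ on $M$, and define $b$ on the matched segments as prescribed. Then \eqref{eq:relation} holds at the points of matched segments outside $M$.

\emph{First step.} Let $U\subseteq X$ be the complement of the matched segments of $a$, and $V\subseteq X$ that of the matched segments of $a'$. Each has $N$ points, $m'$ of them in $M$. Moreover $a(U\setminus M)\subseteq U$ and $a'(V\setminus M)\subseteq V$.

Fix $M_Y\subseteq Y$ of size $m'$. Extend $b$ by bijections $U\to Y$ and $Y\to V$ that send $U\cap M$ to $M_Y$ and $M_Y$ to $V\cap M$. There are
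\[
\bigl(m'!\,(N-m')!\bigr)^2\geqslant4^{-N}(N!)^2
\]
choices. Now $b$ is a permutation of $X_1=X\sqcup Y$ that preserves $M_1=M\sqcup M_Y$.

On $Y\setminus M_Y$ define $a=b^{-1}a'b$ and $a'=bab^{-1}$. The right-hand sides use only the values of $a'$ on $V\setminus M$ and of $a$ on $U\setminus M$, and both maps are injections into $Y$. There are $m'!$ permutations $w$ of $Y$ with $wa=a'$ on $Y\setminus M_Y$. As $m'\geqslant2$, half of them have the same sign as $w|_X$. Choose one of these, and note that its sign is admissible. By Lemma~\ref{lmm:fibres}, at least $e^{-O(N)}g_N/N!$ actions of $G$ on $Y$ send $W$ to it.

In total we have made at least $m'!\cdot N!\,g_N\,e^{-O(N)}$ choices. The permutation $w$ of $X_1$ is even, and \eqref{eq:relation} holds on $X_1\setminus M_1$.

\emph{Second step.} Let $I=X_1\setminus a(X_1\setminus M_1)$, so that $|I|=|M_1|=N_1$. By \eqref{eq:relation} and $bM_1=M_1$, the permutations $b$ and $w$ send $a(X_1\setminus M_1)$ to the same set. Hence $w^{-1}b$ preserves $I$.

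Extend $a$ by arbitrary bijections $M_1\to Z$ and $Z\to I$. There are $(N_1!)^2$ choices, and $a$ becomes a permutation of $X_1\sqcup Z$. On $Z$ define $b=a^{-1}w^{-1}ba$. The right-hand side passes through $I$, so this is a well-defined permutation of $Z$, and \eqref{eq:relation} holds on $Z$. Next define $w$ on $Z$ by $w(a\,b(i))=b\,a(i)$ for $i\in M_1$. This is a permutation of $Z$, and \eqref{eq:relation} holds on $M_1$.

Now $w=bab^{-1}a^{-1}$ everywhere, so $w$ is even. It is even on $X_1$, and therefore also on $Z$. By Lemma~\ref{lmm:fibres}, at least $e^{-O(N_1)}g_{N_1}/N_1!$ actions of $G$ on $Z$ send $W$ to $w|_Z$. All our choices can be read off from the resulting action of $\Gamma$, so multiplying their numbers proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:master}(2)}

We may assume $f^F(\lambda)>-\infty$. Let $\eps>0$ be small. For every word $t$ put
\[
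\pi_t=\eps^2(1-\eps)^{|t|-1}\nu_{|t|}(t),\qquad\text{so that}\qquad\sum_t\pi_t=\eps,\quad\sum_t|t|\pi_t=1.
\]
Choose $L$ with $\sum_{|t|>L}|t|\pi_t\leqslant\eps/2$, and then a small $\theta>0$. Let $\cV$ be a small neighbourhood of $\lambda$. We require that in $\cV$ all frequencies of words of length at most $L$, read in $y^+$ along $a$ or in $y^-$ along $a'$, are within $\theta$ of their values under $\nu$.

Let $\mathcal G$ be the set of coloured $F$-actions on $X=[n_0]$ that have empirical measure in $\cV$, and in which $a$ and $a'$ each have at most $n_0/\sqrt{\log n_0}$ cycles. In a uniform $F$-action each of $a$ and $a'$ is uniform. So by Lemma~\ref{lmm:cycles} the last condition discards a proportion of the actions smaller than every exponential. Proposition~\ref{prop:free} gives
\begin{equation}\label{eq:G}
|\mathcal G|\geqslant n_0!\,g_{n_0}\exp\bigl(n_0f^F(\lambda)-o(n_0)\bigr).
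\end{equation}

For each element of $\mathcal G$ we choose a set $M$. Mark the points independently with probability $\eps$, and apply Chebyshev's inequality as in Lemma~\ref{lmm:mark}, to both $a$ and $a'$. After altering $o(n_0)$ marks, we obtain a set $M$ of size $m=\lfloor\eps n_0\rfloor$ such that each word $t$ with $|t|\leqslant L$ occurs on at least
\[
k_t=\lfloor\max\{0,\pi_t-2\theta\}\,n_0\rfloor
\]
segments of $a$ (read in $y^+$), and on at least $k_t$ segments of $a'$ (read in $y^-$).

Select $k_t$ such segments on each side by a fixed rule, and match them, preserving words, in any of $\prod_tk_t!$ ways. The numbers of unmatched segments and points are
\[
m'=m-\sum_tk_t\geqslant\eps(1-\eps)^Ln_0-1,\qquad N=n_0-\sum_t|t|k_t\leqslant\eps n_0,
\]
provided $\theta$ is small and $n_0$ is large. Apply Lemma~\ref{lmm:close}, and give the new points a fixed colour.

The resulting degree $n_0+N+N_1$ is a linear function of $n_0$ up to $O(1)$, and is at most $(1+3\eps)n_0$. By choosing $n_0$ suitably and adding $O(1)$ global fixed points, we can reach every large degree $n$. The new coloured $F$-action differs from the old one at $O(\eps n)$ points, and it has $O(\eps n)$ mismatches. So it is counted by $Z_n(\cU,\delta)$ if $\eps$ and $\cV$ are small enough.

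The output determines $M=X\cap a^{-1}Z$. It determines the element of $\mathcal G$ except for the original values of $a$ on $M$, for which there are at most $m!$ possibilities. Given these, it also determines the matching. Hence
\[
Z_n(\cU,\delta)\geqslant\frac{|\mathcal G|\cdot N!\,g_N\cdot N_1!\,g_{N_1}}{\#\X_n}\cdot\frac{m'!\prod_tk_t!}{m!}\cdot e^{-O(\eps n)}.
\]
Since $k!\,g_k=(k!)^{1+\kappa}e^{o(k)}$, and $n!/(n_0!\,N!\,N_1!)\leqslant e^{O(\eps\log(1/\eps))n}$, inequality \eqref{eq:G} shows that the first fraction is at least
\[
\exp\bigl(n(f^F(\lambda)-O(\eps\log(1/\eps)))\bigr).
\]
The second fraction is the reciprocal of a multinomial coefficient. As $n_0\to\infty$ and then $\theta\to0$, the logarithm of that coefficient divided by $n_0$ tends to a limit that is at most
\[
-\sum_t\pi_t\log\frac{\pi_t}{\eps}=\Ent(\eps)+\sum_{\ell\geqslant1}\ell\,\eps^2(1-\eps)^{\ell-1}\cdot\frac{H(\nu_\ell)}{\ell}.
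\]
The weights $\ell\eps^2(1-\eps)^{\ell-1}$ sum to 1 and escape to infinity as $\eps\to0$. So this expression tends to $h(\nu)$, and letting $\eps\to0$ completes the proof.\qed

\section{A configuration model and concentration}\label{sec:conc}

\begin{definition}
Fix $\eps\in(0,1)$ and $L\in\mathbb N$. Choose $(a,\psi)\in\Hom(F,S_n)$ uniformly, and choose $M\subseteq[n]$ by marking points independently with probability $\eps$. For each $\ell\leqslant L$, choose a uniformly random matching of maximal size between the $M$-segments of length $\ell$ of $a$ and those of $a'$. Let $b$ send each matched segment onto its partner, in order, and leave it undefined elsewhere. We write $\Q_n$ for the law of this construction and $\xi=(a,\psi,b)$ for its output.
\end{definition}

The metric $d$ extends to such outputs if ``undefined'' is treated as one more value of $b$.

\begin{theorem}\label{thm:model}
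There is $c=c(\Gamma)>0$ such that for each $\eps\in(0,\frac1{20}]$ there is $L$ with the following property. Put $c'=c\,\eps^4/\log^2(1/\eps)$. For large $n$, every $\cA\subseteq\X_n$ with $\PP_n(\cA)\geqslant e^{-c'n}$ satisfies
\[
\Q_n\bigl(d(\xi,\cA)\leqslant5\eps\bigr)\geqslant1-e^{-c'n}.
\]
\end{theorem}

By Strassen's theorem, a uniform $\phi$ can therefore be coupled with $\xi$ so that $d(\phi,\xi)\leqslant5\eps$ with probability at least $1-e^{-c'n}$.

\begin{proof}[Proof of Theorem~\ref{thm:conc}, assuming Theorem~\ref{thm:model}]
Take $\eps=\delta/10$. The $5\eps$-neighbourhoods of the two sets both have $\Q_n$-measure greater than $\frac12$, so they intersect.
\end{proof}

Theorem~\ref{thm:model} follows from two propositions. The first says that $\Q_n$ is concentrated, and the second that it nearly dominates $\PP_n$.

\begin{proposition}\label{prop:Qconc}
There is $c_0=c_0(\Gamma)>0$ such that, for fixed $\eps$, $L$ and $r>0$ and for large $n$, every $1$-Lipschitz function $g$ of $\xi$ satisfies
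\[
\Q_n\bigl(|g-\E_{\Q_n}g|>r\bigr)\leqslant\exp(-c_0r^2n/L^2).
\]
\end{proposition}

\begin{proof}
We use the bounded differences inequality \cite{Mau,McD} in the following form. Consider a function of independent bits and uniform permutations, where the number of bits plus the sum of the degrees is at most $D$. If flipping a bit or composing with a transposition changes it by at most $\Lambda$, then it deviates from its mean by more than $r$ with probability at most $2\exp(-r^2/(2D\Lambda^2))$.

A uniform matching of maximal size becomes a uniform bijection if we pad the smaller side with dummies. A transposition of such a bijection changes $b$ at no more than $2L$ points. So, given $(a,\psi,M)$, the function $g$ is concentrated around its conditional mean $\bar g(a,\psi,M)$, with $D=O(n)$ and $\Lambda=O(L/n)$.

Changing $(a,\psi,M)$ at $j$ points creates and destroys $O(j)$ segments of $a$ and of $a'$. When one segment is added to one side, it either replaces a dummy or is inserted together with a new dummy on the other side. In both cases the old and new uniform bijections can be coupled so that they differ in at most two pairs. Hence $\bar g$ changes by $O(Lj/n)$.

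Condition on the conjugacy classes of the generators of finite order, and write each of them as a uniform conjugate of a fixed permutation. Then $\bar g$ is concentrated around its conditional mean, again with $D=O(n)$ and $\Lambda=O(L/n)$.

It remains to remove the conditioning. By \eqref{eq:torsion} with one colour, outside an event smaller than every exponential each generator of order $q$ has only $o(n)$ points on cycles shorter than $q$. Any two such conjugacy classes have representatives that differ at $o(n)$ points. So the corresponding conditional means differ from each other, and from $\E_{\Q_n}g$, by $o(1)$. Adding the two deviation bounds proves the proposition.
\end{proof}

\begin{proposition}\label{prop:dom}
Fix $\eps\in(0,\frac12)$, $R>0$, and $L$ with $(1+\eps L)(1-\eps)^L\leqslant\eps$. Let $\X_n'$ be as in Lemma~\ref{lmm:mark}. For large $n$, every $\cA\subseteq\X_n'$ satisfies
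\[
\Q_n\bigl(d(\xi,\cA)\leqslant3\eps\bigr)\geqslant\PP_n(\cA)\exp\bigl(-(1-\eps)^Ln-O(Rn)-o(n)\bigr),
\]
where the constant in $O(Rn)$ is absolute.
\end{proposition}

\begin{proof}
For each $\phi\in\cA$ choose $M$ by Lemma~\ref{lmm:mark}, with one colour. Put $m=|M|$. Let $m_\ell$ be the number of $M$-segments of $a$ of length $\ell$, and $m_*=\sum_{\ell>L}m_\ell$.

Since $|M\triangle bM|\leqslant2J$, the $M$-segments and the $bM$-segments of $a'$ coincide with $O(J)$ exceptions. So $b$ matches all but $O(J)$ of the $M$-segments of $a$ and of $a'$ with each other. Keep the pairs of length at most $L$, and add $O(J)$ pairs to obtain a matching $\beta$ of maximal size in each length $\ell\leqslant L$.

Let $\tilde a$ be any of the $m!$ permutations that agree with $a$ off $M$. Replacing $a$ by $\tilde a$ changes neither family of $M$-segments. Hence $(\tilde a,\psi,M,\beta)$ is a possible outcome of the configuration model. Its probability is at least
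\begin{equation}\label{eq:atom}
\frac{\eps^m(1-\eps)^{n-m}}{n!\,g_n\prod_{\ell\leqslant L}m_\ell!}\,n^{-O(J)}.
\end{equation}
By Lemma~\ref{lmm:mark}(2), the proportion of points outside the segments of length at most $L$ is
\[
\sum_{\ell>L}\ell\eps^2(1-\eps)^{\ell-1}+o(1)=(1+\eps L)(1-\eps)^L+o(1)\leqslant\eps+o(1).
\]
So the output of this outcome is within distance $2\eps+o(1)$ of $\phi$.

We bound the number of pairs $(\phi,\tilde a)$ that lead to a given outcome. By Lemma~\ref{lmm:decode}, it suffices to specify the end data, the $O(J)$ short segments on which $b$ differs from $\beta$ together with their images, the bijection on the $m_*$ long segments, and one value of $b$ on each unmarked cycle. Since $J$ and $\cyc(a)$ are $O(Rn/\log n)$, there are at most $e^{O(Rn)}m_*!$ such pairs.

Sum \eqref{eq:atom} over all pairs $(\phi,\tilde a)$, dividing each term by this bound. Each $\phi$ then contributes at least
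\begin{equation}\label{eq:balance}
\frac{e^{-O(Rn)}}{n!\,g_n}\cdot\eps^m(1-\eps)^{n-m}\cdot\frac{m!}{m_*!\prod_{\ell\leqslant L}m_\ell!}.
\end{equation}
The middle factor is $e^{-\Ent(\eps)n+o(n)}$. The geometric distribution with parameter $\eps$ has entropy $\Ent(\eps)/\eps$. As it is memoryless, merging all its values greater than $L$ multiplies this entropy by $1-(1-\eps)^L$. So the last factor of \eqref{eq:balance} is
\[
\exp\bigl((1-(1-\eps)^L)\Ent(\eps)n+o(n)\bigr).
\]
The two factors cancel up to $\exp(-(1-\eps)^L\Ent(\eps)n+o(n))$. We conclude using $\Ent(\eps)\leqslant1$ and $\#\X_n=e^{o(n)}n!\,g_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Take $L=\lceil C_1\eps^{-1}\log(1/\eps)\rceil$. If $C_1=C_1(\Gamma)$ is large enough, then Proposition~\ref{prop:dom} applies and $(1-\eps)^L\leqslant c_0\eps^2/(4L^2)$. Take $R=c_2\eps^2/L^2$ with $c_2=c_2(\Gamma)>0$ small, and choose $c$ so that $c'\leqslant R/4$.

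If $\PP_n(\cA)\geqslant e^{-c'n}$, then $\PP_n(\cA\cap\X_n')\geqslant\frac12e^{-Rn/4}$ for large $n$. Put $g(\xi)=d(\xi,\cA)$. For small enough $c_2$, Proposition~\ref{prop:dom} gives
\[
\Q_n(g\leqslant3\eps)>\exp(-c_0\eps^2n/L^2).
\]
By Proposition~\ref{prop:Qconc} with $r=\eps$, this forces $\E_{\Q_n}g\leqslant4\eps$. Applying that proposition again gives
\[
\Q_n(g>5\eps)\leqslant\exp(-c_0\eps^2n/L^2)\leqslant e^{-c'n}.\qedhere
\]
\end{proof}

\section{Proofs of auxiliary results}\label{sec:aux}

\subsection{Lemma~\ref{lmm:fibres}}

All irreducible representations of $S_n$ are real. By the formulas of Frobenius and Frobenius--Schur, the equations $[c_1,c_2]=\sigma$ and $c_1^2c_2^2=\sigma$ therefore both have
\[
n!\sum_{\chi\in\mathrm{Irr}(S_n)}\frac{\chi(\sigma)}{\chi(1)}
\]
solutions. This is at most $n!$ times the number of partitions of $n$, hence at most $n!\,e^{o(n)}$.

We claim that for even $\sigma$ there are at least $(n-1)!$ solutions. This rests on factorisations into two $n$-cycles, which were counted exactly in \cite{Boc}; a greedy bound suffices here.

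Choose the values of a permutation $\rho$ one at a time. At each step, one value would close a cycle of $\rho$ and one would close a cycle of $\sigma^{-1}\rho$. While $j\geqslant3$ points remain unassigned, we have at least $j-2$ ways to avoid both. When two points remain, there are two completions, of opposite signs, and in each of them $\rho$ and $\sigma^{-1}\rho$ have at most two cycles. As $\sigma$ is even, the completion of sign $(-1)^{n-1}$ makes both of them $n$-cycles. This gives at least $(n-2)!$ choices of $\rho$. For each, take $c_1=\rho$, and let $c_2$ be any of the $n$ permutations conjugating $\rho^{-1}$ to $\rho^{-1}\sigma$. Then $[c_1,c_2]=\sigma$, which proves the claim.

Now sum over the $g_n/(n!)^2$ choices of the other generators of $G$. The upper bound in the lemma follows at once. For the lower bound we need $\psi(W')$ to have the sign of $\sigma$ for a proportion $e^{-o(n)}$ of these choices. If there is no cone point of even order, both are always even. Otherwise some generator has even order $q$. It takes each sign for at least $\tau_q(n-2)=e^{-o(n)}\tau_q(n)$ of its values, as we see by extending a solution on $n-2$ points by the identity or by a transposition.

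The consequences follow by applying the count to the even permutation $\sigma=bab^{-1}a^{-1}$, for each $(a,b)\in S_n^2$.\qed

\subsection{Lemma~\ref{lmm:cycles}}

For a positive integer $\theta$, the mean of $\theta^{\cyc(\sigma)}$ over $S_n$ is $\binom{n+\theta-1}{n}$. For $\theta=\lceil n/\log^2n\rceil$ this is $e^{o(n)}$, and $\log\theta=(1-o(1))\log n$. Markov's inequality completes the proof.\qed

\end{document}
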